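# A height gap over fields generated by torsion points of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larsen proved that the Mordell–Weil group of an abelian variety $A$ over its torsion field $K(A_{\rm tor})$ is free modulo torsion. It is conjectured, more strongly, that non-torsion points over this field have height bounded away from zero. We prove this, in every dimension and over every number field, when $A$ has at least one place of potentially supersingular reduction. We also describe the small points in $p$-adic Lie extensions. Under a ramification condition predicted by Fontaine and Mazur, they are division points of points over one fixed number field. For abelian varieties satisfying the Mumford–Tate conjecture, this gives a height gap over $K(A[N^\infty])$ and the $N^\infty$-division case of a conjecture of Rémond.

## 1. Introduction

Throughout, $K$ is a number field and $A$ is a nonzero abelian variety over $K$. The letter $X$ denotes either $\mathbb G_m$ or an arbitrary abelian variety over $K$, written additively.

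For $P\in X(\bar K)$, let $\|P\|$ be the Weil height if $X=\mathbb G_m$. Otherwise let it be the square root of the Néron–Tate height of a fixed symmetric ample line bundle. This is a Galois-invariant seminorm that vanishes exactly on torsion points. We write $\bar P$ for the class of $P$ in $X(\bar K)\otimes\mathbb Q$.

We say that $X$ has a **gap** over an algebraic extension $L/K$ if there is $c>0$ with $\|P\|\ge c$ for all non-torsion $P\in X(L)$. This is also called the Bogomolov property.

Larsen [La] proved that $A(K(A_{\rm tor}))$ is free modulo torsion. A gap implies freeness, but the converse fails for general fields [GHP]. A gap for $A$ over $K(A_{\rm tor})$ is predicted by David's relative Lehmer conjecture; see [Ha].

### Previous results

- Every $X$ has a gap over $K^{\rm ab}$. This is due to Amoroso–Dvornicich and Amoroso–Zannier for $\mathbb G_m$ [AD, AZ], and to Baker–Silverman for abelian varieties [BS]. It settles the case where $A$ has complex multiplication.
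- Habegger [Ha] proved that $\mathbb G_m$ and $E$ have gaps over $\mathbb Q(E_{\rm tor})$ for every elliptic curve $E/\mathbb Q$. Sahu [Sa] treats elliptic curves over number fields with a real place. Amoroso–Terracini [AT] and Piras [Pir] treat the Weil height for certain modular Galois representations.
- Conti–Terracini [CT] proved a gap for $\mathbb G_m$ over $p$-adic Lie extensions under three hypotheses: inertia is open in a decomposition group, a normal closure condition holds, and a suitable central element exists. They pose the problem of treating the $p$-power torsion of abelian varieties not of $\mathrm{GL}_2$-type.
- For small points of $\mathbb G_m$ in radical extensions, see [Am, CDPT].

A recent survey is [Te]. To my knowledge, no gap over $K(A_{\rm tor})$ was known for any $A$ with $\dim A\ge2$ and $\operatorname{End}A_{\bar K}=\mathbb Z$.

### New results

**Theorem A.** *Suppose that $A$ has potentially supersingular reduction at one finite place. More generally, suppose that at one place of potentially good reduction, a positive power of the Frobenius endomorphism lifts to $\operatorname{End}(A_{\bar K})\otimes\mathbb Q$. Then every $X$ has a gap over $K^{\rm ab}(A_{\rm tor})$.*

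There is no condition on the residue characteristic, on the ramification of the place, or on the Galois image.

For example, let $g\ge2$ and let $p\equiv-1\pmod{4g+2}$ be prime. Let $f\in\mathbb Z[x]$ be monic with $f\equiv x^{2g+1}+1\pmod p$. The reduction of $y^2=f(x)$ is a quotient of the Fermat curve of degree $p+1$, so its Jacobian is supersingular. Theorem A therefore applies to a positive proportion of the Jacobians given by monic $f$ of degree $2g+1$. Almost all of these have geometric endomorphism ring $\mathbb Z$ [Za].

Call $L/K$ a **Lie extension** if it is a compositum of Galois extensions $L_p/K$, for $p$ in a finite set of primes, with $\operatorname{Gal}(L_p/K)$ a $p$-adic Lie group. Call it **wild** if every Galois subextension whose wild inertia groups are all finite is finite over $K$. The tame Fontaine–Mazur conjecture [FM] predicts that every Lie extension ramified at only finitely many places is wild.

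**Theorem B.** *Let $L/K$ be a Lie extension.*

1. *There are $c>0$ and a Galois subextension $L_0/K$ with finite wild inertia groups such that every $P\in X(L)$ with $\|P\|<c$ has a nonzero multiple in $X(L_0)$. In particular, if $L/K$ is wild, then $L_0$ is a number field.*
2. *If $L/K$ is wild and ramified at only finitely many places, then $X$ has a gap over $L$ if and only if $X(L)$ is free modulo torsion.*
3. *If $L/K$ is wild and is cut out by a semisimple $p$-adic representation, then every $X$ has a gap over $L$. This applies to the $\mathfrak p$-adic representation of every newform of weight at least $2$, for every $\mathfrak p$.*

Here and below, "a nonzero multiple" of $P$ means $mP$ for some integer $m\neq0$.

**Theorem C.** *Suppose that $A$ satisfies the Mumford–Tate conjecture, and let $N\ge2$.*

1. *Every $X$ has a gap over $K^{\rm ab}(A[N^\infty])$.*
2. *Let $\Gamma\subset A(K)$ be a subgroup, and let $L$ be generated over $K$ by all points $P$ with $N^nP\in\Gamma$ for some $n$. There is $c>0$ such that every $P\in A(L)$ with $\|P\|<c$ has a nonzero multiple in the $\operatorname{End}(A_{\bar K})$-module generated by $\Gamma$.*

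The Mumford–Tate conjecture is known if $\dim A\le3$, if $\dim A$ is odd and $\operatorname{End}A_{\bar K}=\mathbb Z$, and for products of varieties that satisfy it; see [Pi, Co]. In these cases Theorem C is unconditional, with no hypothesis on reduction. Rémond's conjecture [Ré] predicts (2) for the field generated by all division points of $\Gamma$.

I do not prove a gap over $K(A_{\rm tor})$ for every $A$. The main step, Theorem 3.1, holds for every $A$ at every finite place. The hypothesis of Theorem A is used only afterwards, to treat points of bounded ramification.

### Method

We use congruences coming from Frobenius and from the last ramification group, as in [AD, AZ, BS, ADZ, Ha]. Sen's ramification theorem was brought to this problem in [CT]. Central homotheties are used as in [La, Ha, AT].

Two ingredients are new. First, we take the last ramification group for the Galois action on $\bar P$ rather than on $P$. A uniform annihilation result for $H^1$ (Lemma 3.2) then removes the torsion ambiguity, without any central element. Second, we bound the relevant conjugacy class by counting elements of order $p$ in a powerful $p$-group. Together these replace the three hypotheses of [CT].

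## 2. Points close to the origin

Fix a place $v\mid p$ of $K$ and an embedding $\bar K\subset\bar K_v$. Normalize the valuation on $\bar K_v$ by $\operatorname{ord}(K_v^\times)=\mathbb Z$, and let $\bar O$ be its valuation ring.

Call $X$ *split at $v$* if $X=\mathbb G_m$, or if $X$ has semistable reduction with split toric part. This always holds after a finite extension of $K$. We assume it in Lemmas 2.1 and 2.2.

Let $\mathcal X/O_v$ be $\mathbb G_m$ or the identity component of the Néron model. For $\delta>0$ put
$$U(\delta)=\ker\bigl(\mathcal X(\bar O)\to\mathcal X(\bar O/\{x:\operatorname{ord}x\ge\delta\})\bigr).$$
These are the points of the formal group whose coordinates have valuation at least $\delta$. The groups $U(\delta)$ form a basis of neighbourhoods of the origin in $X(\bar K_v)$.

**Lemma 2.1.** *For $\delta,\theta>0$ there is $c(\delta,\theta)>0$ with the following property. If $R\in X(\bar K)$ is not torsion, and a proportion at least $\theta$ of its $K$-conjugates lie in $U(\delta)$, then $\|R\|\ge c(\delta,\theta)$.*

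*Proof.* Embed $X$ in $\mathbb P^n_K$ with the origin at $(1:0:\dots:0)$. For $\mathbb G_m$ use $x\mapsto(1:x-1)$. The projective Weil height $h_0$ is bounded by a constant $C$ on $\{P:\|P\|\le1\}$. Choose $t>0$ with $\theta t/[K:\mathbb Q]>C$.

In the formal group, multiplication by $p$ has linear term $p$ and integral higher terms. Hence
$$pU(\delta)\subset U(\min(2\delta,\delta+1)).$$
So there is $k$, depending only on $\delta$ and $t$, such that on $p^kU(\delta)$ we have $x_0\ne0$ and $|x_i/x_0|_p\le e^{-t}$ for all $i\ge1$.

The point $R'=p^kR$ is not the origin, and $x_0(R')\ne0$ because this holds for a conjugate. Thus $z=(x_i/x_0)(R')$ is nonzero for some $i\geq1$. Keeping only the contribution of $v$ to the height of $1/z$ gives
$$h_0(R')\ge h(z)=h(1/z)\ge\frac{\theta t}{[K:\mathbb Q]}>C.$$
Therefore $\|R'\|>1$, and $\|R\|>p^{-k}$. ∎

**Lemma 2.2.** *Let $F/K_v$ be finite Galois. Suppose that $\sigma\in\operatorname{Gal}(F/K_v)$ satisfies $\operatorname{ord}(\sigma x/x-1)\ge\delta$ for all $x\in F^\times$. Then $\sigma Q-Q\in U(\delta)$ for all $Q\in X(F)$.*

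*Proof.* Raynaud's uniformization [BL] gives an extension
$$0\to\mathbb G_m^r\to\mathcal E\to\mathcal B\to0$$
over $O_v$, with $\mathcal B$ an abelian scheme. It also gives a Galois-equivariant surjection $\mathcal E(F)\to X(F)$ that identifies the formal groups of $\mathcal E$ and $\mathcal X$. For $X=\mathbb G_m$, take $\mathcal E=\mathbb G_m$.

The group $\mathcal E(O_F)$ surjects onto $\mathcal B(O_F)=\mathcal B(F)$. So $\mathcal E(F)$ is generated by $(F^\times)^r$ and $\mathcal E(O_F)$. On the first group the assertion is the hypothesis. On the second it holds because $\operatorname{ord}(\sigma x-x)\ge\delta$ for all $x\in O_F$. ∎

**Lemma 2.3.** *Let $L/K$ be Galois and unramified at $v$. If a positive power $\phi$ of the Frobenius at $v$ is central in $\operatorname{Gal}(L/K)$, then every $X$ has a gap over $L$.*

*Proof.* The hypothesis survives finite extension of $K$, so assume that $X$ is split at $v$. Let $\phi$ act on the residue field by $x\mapsto x^q$. The $q$-Frobenius of the special fibre of $\mathcal X$ is killed by a monic $\chi\in\mathbb Z[t]$ whose roots have absolute value $q^{1/2}$ or $q$. No root is a root of unity, so $\chi(\phi)$ is injective on $X(L)\otimes\mathbb Q$. Let $P\in X(L)$ be non-torsion.

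Suppose that $X$ is an abelian variety, and let $m$ be the order of its geometric component group at $v$. Put $R=m\chi(\phi)P$. Each conjugate $gR=m\chi(\phi)gP$ reduces to the origin. It is defined over an unramified extension, so it lies in $U(1)$. Lemma 2.1 bounds $\|R\|$ from below, and $\|R\|$ is at most a constant times $\|P\|$.

Suppose that $X=\mathbb G_m$. If at least half of the conjugates of $P$ are units at $v$, argue in the same way with $R=(\phi-q)P$ and $\theta=1/2$. Otherwise at least half of them have nonzero integral valuation, and then
$$2\|P\|\ge\frac{\log p}{2[K:\mathbb Q]\operatorname{ord}(p)}.\qquad∎$$

## 3. Small points have bounded wild ramification

Let $L/K$ be Galois with group $G$. Let $W\subset G$ be the wild inertia group at $v\mid p$, and let $G^u$ be the ramification groups at $v$ in the upper numbering. Consider the following condition.

> $(*)_v$ Some open subgroup of $W$ lies in a closed normal subgroup of $G$ that is a $p$-adic Lie group.

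**Theorem 3.1.** *Assume $(*)_v$. There are $c>0$ and a closed normal pro-$p$ subgroup $J\subset G$, with $J\cap W$ open in $W$, such that $J$ fixes $\bar P$ for every $P\in X(L)$ with $\|P\|<c$.*

We use three known facts.

**(F1)** [DDMS] A compact $p$-adic Lie group of dimension $d$ has a characteristic open uniform pro-$p$ subgroup $H$. Every closed subgroup of $H$ is topologically generated by $d$ elements. The $p^i$-th powers form an open subgroup $H^{p^i}$ of index $p^{id}$. The finite quotients of $H$ are powerful.

**(F2)** [FA] In a finite powerful $p$-group $B$, the number of solutions of $x^{p^i}=1$ is $[B:B^{p^i}]$. Thus a finite quotient of $H$ has at most $p^{id}$ such elements.

**(F3)** (Sen [Se1]) Let $F$ be a complete discretely valued field of characteristic zero, with perfect residue field of characteristic $p$ and absolute ramification index $e$. Let $I$ be the Galois group of a totally ramified infinite $p$-adic Lie extension of $F$, and let $I_0\subset I$ be open and uniform. Then there is $a\geq0$ such that
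$$I^{ne+a}\subset I_0^{p^n}\subset I^{ne-a}$$
for all large $n$. The outer terms are upper ramification groups.

The point of the next lemma is that $H'$ does not depend on $\Delta$.

**Lemma 3.2.** *Let $H$ be uniform of dimension $d$. Let $T$ be a discrete $H$-module that embeds as a group in $(\mathbb Q/\mathbb Z)^n$. There is an open subgroup $H'\subset H$ with the following property. For every open normal $\Delta\subset H$ and every $\sigma\in H'$ with $\sigma^p\in\Delta$, the operator $p(\sigma-1)$ kills $H^1(\Delta,T)$.*

*Proof.* Put $r=nd$ and $H'=H^{p^{2r^2}}$. Since $\Delta$ is pro-$p$, we have
$$\mathcal H:=H^1(\Delta,T)=H^1(\Delta,T[p^\infty]).$$
A cocycle is determined by its values on $d$ generators of $\Delta$. So $\mathcal H$ is a subquotient of $(\mathbb Q_p/\mathbb Z_p)^r$, and its Pontryagin dual is generated over $\mathbb Z_p$ by $r$ elements. The ring $\mathcal R=\operatorname{End}(\mathcal H)$ is therefore generated as a $\mathbb Z_p$-module by $r^2$ elements.

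The group $H$ acts on $\mathcal H$ through $H/\Delta$. Its image in $(\mathcal R/p^2\mathcal R)^\times$ is a $p$-group of order at most $p^{2r^2}$. Hence $\sigma\in H'$ acts as $1+y$ with $y=p^2y'$ and $y'\in\mathcal R$. If $\sigma^p\in\Delta$, then
$$0=(1+y)^p-1=py(1+z),\qquad z=py'\sum_{j=2}^p\binom pj y^{j-2}\in p\mathcal R.$$
Since $1+z$ is a unit, $py=0$. ∎

*Proof of Theorem 3.1.*

**Step 1: reductions.** By $(*)_v$ and (F1), there is a closed uniform subgroup $H$, normal in $G$, with $H\cap W$ open in $W$.

It suffices to find $c>0$ and an open subgroup of $W$ that fixes every $\bar P$ with $\|P\|<c$. Indeed, this set of classes is $G$-stable, so its pointwise stabilizer in $H$ is then a suitable $J$.

This reformulated assertion may be proved after replacing $K$ by a finite extension $K_1$ and $L$ by $LK_1$. That replaces $G$ and $W$ by open subgroups and preserves $(*)_v$. We may therefore assume that $X$ is split at $v$, and choose $H$ afresh. We may also assume that $W$ is infinite.

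Put $d=\dim H$ and $T=X(L)_{\rm tor}$, and take $H'$ from Lemma 3.2.

**Step 2: constants independent of the point.** The group $W$ is a $p$-adic Lie group. Write the inertia group as $I=W\rtimes C$, with $C$ abelian of order prime to $p$. Let $C'$ be the kernel of the action of $C$ on the finite Frattini quotient of $W$. By coprimality, $C'$ centralizes $W$, so it is normal in $I$. The quotient $I/C'$ is a $p$-adic Lie group containing $W$ as an open subgroup.

Apply (F3) to $I/C'$, over the completion of $K_v^{\rm ur}$. The upper numbering is compatible with quotients. So for an open uniform $W_0\subset W$ and all large $n$,
$$G^{ne+a}\subset W_0^{p^n}\subset G^{ne-a}.$$
In particular, the groups $G^u$ for $u>0$ form a basis of open subgroups of $W$.

Choose an integer $k$ with $ke\ge e+2a+2$. The inclusions show that there is $u_0\ge2$ such that, for all $u\ge u_0$,
$$G^{u-1}\subset H',\qquad x^{p^k}\in G^{u+1}\quad\text{for all }x\in G^{u-1}.\tag{1}$$

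Now let $P\in X(L)$ be such that $G^{u_0}$ does not fix $\bar P$. We will bound $\|P\|$ from below.

**Step 3: removing the torsion ambiguity.** Let $G_P$ be the pointwise stabilizer of the orbit $G\bar P$. It is open and normal in $G$. Put $\Delta=H\cap G_P$, which is open in $H$ and normal in $G$.

Let $u\ge u_0$ be the largest real number for which $G^u$ has nontrivial image in $G/G_P$. Choose $\sigma\in G^u$ whose image has order $p$. Then
$$\sigma\in H',\qquad\sigma^p\in\Delta,\qquad G^{u+1}\subset\Delta.$$
After replacing $P$ by a conjugate, we have $\sigma\bar P\ne\bar P$.

Consider the $H$-equivariant exact sequence
$$X(L)^\Delta\longrightarrow(X(L)/T)^\Delta\longrightarrow H^1(\Delta,T).$$
By Lemma 3.2 there is $Q\in X(L)^\Delta$ with $\bar Q=p(\sigma-1)\bar P$. Put $R=\sigma Q-Q$.

The element $\sigma$ acts with finite order, hence semisimply, on the $\mathbb Q$-span of $G\bar P$. Therefore
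$$\bar R=p(\sigma-1)^2\bar P\ne0,\qquad\|R\|\le4p\|P\|.\tag{2}$$

**Step 4: a uniform congruence.** Let $M$ be the Galois closure of $K(Q)$ over $K$. Since $\Delta$ is normal in $G$, it fixes $M$. Put $\mathsf G=\operatorname{Gal}(M/K)$, let $\mathsf H$ be the image of $H$ in $\mathsf G$, and let $F\subset\bar K_v$ be the completion of $M$.

We have $\mathsf G^{u+1}=1$. By (1), $\mathsf G^{u-1}$ is a subgroup of $\mathsf H$ of exponent dividing $p^k$. By (F2), $|\mathsf G^{u-1}|\le p^{kd}$. Thus the Herbrand function of $F/K_v$ satisfies
$$\psi(u)=\int_0^u[\mathsf G^0:\mathsf G^t]\,dt\ \ge\ [\mathsf G^0:\mathsf G^{u-1}]\ \ge\ p^{-kd}|\mathsf G^0|.$$

The image of $\sigma$ lies in the lower ramification group $\mathsf G_i$, where $i=\lceil\psi(u)\rceil\ge1$. If $\varpi$ is a uniformizer of $F$, then $\sigma x/x\equiv1\pmod{\varpi^i}$ holds for $x=\varpi$ and for all units $x$. As $\operatorname{ord}\varpi=1/|\mathsf G^0|$, we obtain
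$$\operatorname{ord}(\sigma x/x-1)\ge p^{-kd}\qquad(x\in F^\times).\tag{3}$$

**Step 5: many conjugates.** Every $\mathsf G$-conjugate of the image of $\sigma$ lies in $\mathsf H$ and has order dividing $p$. By (F2), there are at most $p^d$ of them. So the centralizer of this image has index at most $p^d$ in $\mathsf G$.

For $g$ in the centralizer, (3) and Lemma 2.2 give
$$gR=\sigma(gQ)-gQ\in U(p^{-kd}).$$
Lemma 2.1 and (2) now yield
$$\|P\|\ge\frac{c(p^{-kd},p^{-d})}{4p}.$$
This bound is independent of $P$, and $G^{u_0}$ is open in $W$. ∎

## 4. Proof of Theorem A

Theorem 3.1 concerns points modulo torsion. A central element converts it into a statement about points.

**Lemma 4.1.** *Let $L/K$ be Galois with group $G$. Let $J\subset G$ be a closed subgroup whose order involves only primes dividing $N$. Suppose that:*

- *$J$ fixes $\bar P$ for all $P\in X(L)$ with $\|P\|$ sufficiently small;*
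- *there are $\tau\in G$ commuting with $J$, and integers $m\ge1$ and $\lambda\ge2$, such that $m(\tau-\lambda)$ kills $X(L)[N^\infty]$.*

*If $X$ has a gap over $L^J$, then it has a gap over $L$.*

*Proof.* For small $P$, the cocycle $j\mapsto jP-P$ on $J$ has torsion values. Its prime-to-$N$ part is a coboundary. After changing $P$ by a torsion point, we may thus assume that its values lie in $X(L)[N^\infty]$.

Put $Q=m(\tau-\lambda)P$. Then $jQ-Q=m(\tau-\lambda)(jP-P)=0$ for all $j\in J$, so $Q\in X(L^J)$. The lemma follows from
$$m(\lambda-1)\|P\|\le\|Q\|\le m(\lambda+1)\|P\|.\qquad∎$$

**Lemma 4.2.** *Let $L\subset K^{\rm ab}(A_{\rm tor})$ be Galois over $K$. Then $(*)_v$ holds at every finite place $v$. Moreover, for every $X$ and $N\ge2$, some central element of $\operatorname{Gal}(L/K)$ acts on $X(L)[N^\infty]$ as multiplication by an integer $\lambda\ge2$.*

*Proof.* Both assertions pass to Galois subextensions, so take $L=K^{\rm ab}(A_{\rm tor})$.

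Let $v\mid p$. Consider the elements of $G$ that fix the prime-to-$p$ torsion of $A$ and whose image in $\operatorname{Gal}(K^{\rm ab}/K)$ lies in the inertia group at $v$. They form a closed normal subgroup. By class field theory, it embeds in the product of $\mathrm{GL}(T_pA)$ and a quotient of $O_v^\times$, so it is a $p$-adic Lie group. By the semistable reduction theorem, it contains an open subgroup of $W$. This proves $(*)_v$.

Put $A'=A\times X$ if $X$ is an abelian variety, and $A'=A$ otherwise. Serre [S] proved that, over a finite extension of $K$, the Galois image on $\prod_\ell T_\ell A'$ is the product of the $\ell$-adic images. Bogomolov [Bo] proved that each $\ell$-adic image contains an open subgroup of the homotheties.

So, for large $j$, some Galois element $\tau$ acts as $1+N^j$ on $A'[N^\infty]$ and trivially on the prime-to-$N$ torsion. Its image in $G$ is central. Take $\lambda=1+N^j$ if $X$ is an abelian variety. If $X=\mathbb G_m$, the Weil pairing shows that $\lambda=(1+N^j)^2$ works. ∎

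**Lemma 4.3.** *Suppose that $A$ has good reduction at $v$, with residue field of order $q=p^f$. Suppose that $\pi\in\operatorname{End}_K(A)\otimes\mathbb Q$ reduces to the $q$-Frobenius. Then there are $m\ge1$ and $\phi\in\operatorname{Gal}(\bar K_v/K_v)$ such that $\phi$ induces $x\mapsto x^{q^m}$ on the residue field and is central in $\operatorname{Gal}(K^{\rm ab}(A_{\rm tor})/K)$.*

*Proof.* The representation $V=V_pA$ is crystalline at $v$. By the comparison with crystalline cohomology [Fo], the linear operator $\varphi^f$ on $D_{\rm cris}(V^\vee)$ is induced by $\pi$.

Let $Y\subset\operatorname{End}(V)$ be the commutant of $\pi$, with Galois acting by conjugation. Then $\varphi^f=1$ on $D_{\rm cris}(Y)$. Hence $\varphi^f=1$ on $D_{\rm cris}(Y')$ for every $Y'$ in the Tannakian category of local Galois representations generated by $Y$.

If such a $Y'$ is unramified, then $\varphi^f$ is induced by the inverse of the Frobenius acting on $Y'$. So every unramified $Y'$ is trivial.

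Let $\mathbf I\lhd\mathbf D$ be the Zariski closures in $\mathrm{GL}(Y)$ of the images of the inertia and decomposition groups. Applying the last statement to a faithful representation of $\mathbf D/\mathbf I$ gives $\mathbf I=\mathbf D$.

By Sen [Se2], the image of inertia on a Hodge–Tate representation is open in the $\mathbb Q_p$-points of its Zariski closure. So it has finite index in the compact image of the decomposition group. If $\phi_0$ lifts Frobenius, there are therefore $m\ge1$ and an inertia element $i$ such that $\phi=\phi_0^mi$ acts trivially on $Y$.

The algebra $Y$ contains the global Galois image on $V$, so $\phi$ commutes with that image. On $V_\ell A$ for $\ell\ne p$, the element $\phi$ acts as $\pi^m$, which also commutes with Galois. Hence $\phi$ is central. ∎

*Proof of Theorem A.* Enlarging $K$ only enlarges $L=K^{\rm ab}(A_{\rm tor})$. So we may assume the hypotheses of Lemma 4.3 at a place $v\mid p$.

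By Lemma 4.2, Theorem 3.1 applies at $v$. Let $J$ be the resulting subgroup and put $L_0=L^J$. By Lemmas 4.1 and 4.2 with $N=p$, it suffices to prove a gap over $L_0$.

Since $A$ has good reduction, the inertia group of $L/K$ at $v$ embeds in the product of $\mathrm{GL}(T_pA)$ and a quotient of $O_v^\times$. Thus $W$ is open in it. As $J\cap W$ is open in $W$, the inertia group of $L_0/K$ is finite.

Choose a finite Galois subextension $K_1/K$ of $L_0$ such that $L_0/K_1$ is unramified above $v$. A positive power of the element $\phi$ of Lemma 4.3 fixes $K_1$. It is a central positive power of Frobenius in $\operatorname{Gal}(L_0/K_1)$. Lemma 2.3 finishes the proof. ∎

## 5. Lie extensions

We first give a criterion for wildness.

**Lemma 5.1.**

1. *Let $L/K$ be a $p$-adic Lie extension with Lie algebra $\mathfrak g$. Suppose that, for each nonabelian simple quotient $\mathfrak s$ of $\mathfrak g$, the Lie algebra of some inertia group above $p$ has nonzero image in $\mathfrak s$. Then $L/K$ is wild.*
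2. *A compositum of wild $p$-adic Lie extensions $L_p/K$, for finitely many distinct primes $p$, is wild.*

*Proof.* (1) Let $L_0/K$ be an infinite Galois subextension with finite wild inertia groups. Its inertia groups above $p$ are virtually pro-$p$, hence finite. By hypothesis, its Lie algebra has no nonabelian simple quotient. It therefore has a one-dimensional quotient.

This gives a $\mathbb Z_p$-extension of a number field with finite, hence trivial, inertia above $p$. Such an extension is unramified everywhere, contrary to the finiteness of the class number.

(2) Let $G$ be the Galois group of the compositum, and let $G_p'$ be the subgroup fixing all $L_\ell$ with $\ell\ne p$. An open subgroup of $G$ lies in a product of pro-$p$ groups for distinct $p$, so it is the product of its Sylow subgroups. Thus $\prod_pG_p'$ is open in $G$, and $G_p'$ contains an open subgroup of each wild inertia group above $p$.

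Let $J\subset G$ be a closed normal subgroup that meets every wild inertia group in an open subgroup. Wild inertia groups of $L_p/K$ away from $p$ are automatically finite. Since $L_p/K$ is wild, $J\cap G_p'$ has open image in $\operatorname{Gal}(L_p/K)$. Hence it is open in $G_p'$, and $J$ is open in $G$. ∎

*Proof of Theorem B.*

(1) Write $L=\prod_{p\in S}L_p$. The groups $G'_p$ in the preceding proof show that $(*)_v$ holds for every $v$ above $S$. Let $J$ be the product of the finitely many subgroups given by Theorem 3.1, and let $c$ be the least of the constants. Then $L_0=L^J$ has finite wild inertia groups.

If $\|P\|<c$, the points $jP-P$ for $j\in J$ form a finite set of torsion points. If $m\geq1$ kills them all, then $mP\in X(L_0)$.

(2) Put $\Lambda=X(L)/X(L)_{\rm tor}$. Suppose there is a gap. Then every finite-rank subgroup of $\Lambda$ is discrete in its real span, and so is finitely generated. Since $\Lambda$ is countable, it is free by Pontryagin's criterion.

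Conversely, suppose that $\Lambda$ is free. The field $L_0$ from (1) is a number field. Put
$$\Lambda_0=\Lambda\cap(X(L_0)\otimes\mathbb Q).$$
By (1) and Northcott's theorem, it suffices to find $m\ge1$ such that $m\Lambda_0$ lies in the image of $X(L_0)$.

If $X$ is an abelian variety, $\Lambda_0$ is free of finite rank by the Mordell–Weil theorem, so $m$ exists.

If $X=\mathbb G_m$, choose a finite set $\Sigma$ of places of $L_0$ such that $L/L_0$ is unramified outside $\Sigma$ and the ring $O_\Sigma$ of $\Sigma$-integers is principal. Elements of $\Lambda_0$ have integral valuations outside $\Sigma$. So $\Lambda_0$ is generated by the image of $L_0^\times$ and by $\Lambda\cap(O_\Sigma^\times\otimes\mathbb Q)$. The latter group is free of finite rank, so again $m$ exists.

(3) Semisimplicity implies that the Lie algebra $\mathfrak g$ of $\operatorname{Gal}(L/K)$ is reductive. By (1), some open uniform subgroup $J$ fixes $\bar P$ for all small $P$.

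Let $V\subset V_pX$ be the rational Tate module of $X(L)[p^\infty]$. The image of $\mathfrak g$ in $\operatorname{End}(V)$ contains the identity. This follows from [Bo] for abelian varieties, and from the cyclotomic character for $\mathbb G_m$. Since $\mathfrak g$ is reductive, the identity is the image of a central element $z$.

For an integer $\lambda\ge2$ that is $p$-adically close enough to $1$, the element $\tau=\exp((\log\lambda)z)$ is central in $J$ and acts on $V$ as $\lambda$. Let $m$ be the index in $X(L)[p^\infty]$ of its maximal divisible subgroup. Then $m(\tau-\lambda)$ kills $X(L)[p^\infty]$. Lemma 4.1 and Northcott's theorem give the gap.

Finally, the representation of a newform of weight $k\ge2$ is irreducible, with values in $\mathrm{GL}_2(E)$ for a finite extension $E/\mathbb Q_p$. Its Hodge–Tate weights differ by $k-1$, so inertia at $p$ has infinite projective image.

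In $\mathfrak{gl}_2(E)$, the centralizer of a nonscalar element is abelian. So either $\mathfrak g$ is abelian, or $[\mathfrak g,\mathfrak g]$ is simple and the centre of $\mathfrak g$ consists of scalars. In both cases Lemma 5.1(1) shows that the extension is wild. ∎

## 6. Proof of Theorem C

Fix $\bar K\subset\mathbb C$. Let $\mathfrak m\subset\operatorname{End}H_1(A(\mathbb C),\mathbb Q)$ be the Lie algebra of the Mumford–Tate group, which is reductive. The Mumford–Tate conjecture says that $\operatorname{Gal}(K(A[p^\infty])/K)$ has Lie algebra $\mathfrak m\otimes\mathbb Q_p$ for every $p$. We use it only in the next lemma. A similar use of the conjecture occurs in work of Kisin and Mocz on Faltings heights in isogeny classes.

**Lemma 6.1.** *If $A$ satisfies the Mumford–Tate conjecture, then $K(A[p^\infty])/K$ satisfies the hypothesis of Lemma 5.1(1).*

*Proof.* Let $\mathfrak s$ be a nonabelian simple ideal of $\mathfrak m$. Its centroid $E=\operatorname{End}_{\mathfrak s}(\mathfrak s)$ is a number field. The simple ideals of $\mathfrak s\otimes\mathbb Q_p$ are $\mathfrak s_\lambda=\mathfrak s\otimes_EE_\lambda$, for the places $\lambda\mid p$ of $E$. We may enlarge $K$, and it suffices to show that some inertia group above $p$ has infinite image on each $\mathfrak s_\lambda$.

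The Mumford–Tate group acts nontrivially on $\mathfrak s$. So this Hodge structure has nonzero parts of types $(1,-1)$ and $(-1,1)$. Both a projector onto $\mathfrak s$ and the action of $E$ are given by Hodge tensors.

By Deligne [De], after enlarging $K$, these tensors are Galois-invariant and have de Rham realizations over $K$. By Blasius [Bl], the two realizations correspond under the $p$-adic comparison isomorphism at every $v\mid p$. We obtain a filtered $K\otimes_{\mathbb Q}E$-module $\mathfrak s_{\rm dR}$ with $\operatorname{gr}^1\mathfrak s_{\rm dR}\ne0$, and $E$-linear filtered isomorphisms
$$D_{{\rm dR},v}(\mathfrak s\otimes\mathbb Q_p)\cong\mathfrak s_{\rm dR}\otimes_KK_v.$$

For each $\lambda$, the space $(\operatorname{gr}^1\mathfrak s_{\rm dR})\otimes_EE_\lambda$ is a nonzero module over $K\otimes\mathbb Q_p=\prod_{v\mid p}K_v$. Its $v$-component is therefore nonzero for some $v$. Thus $\mathfrak s_\lambda$ has a nonzero Hodge–Tate weight at $v$, and inertia at $v$ has infinite image on it. ∎

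*Proof of Theorem C(1).* Put $L=K^{\rm ab}(A[N^\infty])$ and $G=\operatorname{Gal}(L/K)$. By Lemma 4.2, Theorem 3.1 applies at each $v\mid N$. Let $J$ be the product of the resulting subgroups.

By Lemmas 6.1 and 5.1, $K(A[N^\infty])/K$ is wild. So $J$ has open image in its Galois group. The group $Z=\operatorname{Gal}(L/K(A[N^\infty]))$ is abelian, and $JZ$ is open in $G$. Thus $L^J$ is an abelian extension of the number field $L^{JZ}$.

By [AZ, BS], $X$ has a gap over $L^J$. Lemmas 4.1 and 4.2 give a gap over $L$. ∎

For part (2), put $K_\infty=K(A_{\rm tor})$ and write $\hat T$ for the full Tate module. We use the following theorem of Ribet and Bertrand [Ri, Be].

> Let $y\in A^r(K)$, and let $B_y$ be the identity component of the Zariski closure of $\mathbb Zy$. Let $M_y$ be generated over $K_\infty$ by all division points of $y$. The Kummer map identifies $\operatorname{Gal}(M_y/K_\infty)$ with an open subgroup of $\hat TB_y$.

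*Proof of Theorem C(2).* Enlarge $K$ so that all endomorphisms of $A$ are defined over $K$. Replace $\Gamma$ by the $\operatorname{End}(A)$-module it generates.

The field $L$ is the compositum, over $p\mid N$, of the fields $L_p$ generated by the $p$-power division points of $\Gamma$. Each $L_p/K$ is a $p$-adic Lie extension, and $L_p$ is abelian over $K(A[p^\infty])$. The Lie algebras of these two extensions of $K$ therefore have the same nonabelian simple quotients. By Lemmas 6.1 and 5.1, $L/K$ is wild.

By Theorem B(1), after replacing $K$ by a finite extension inside $L$, every sufficiently small $P\in A(L)$ satisfies $\bar P\in A(K)\otimes\mathbb Q$.

Since $\operatorname{End}(A)\otimes\mathbb Q$ is semisimple, there is an $\operatorname{End}(A)$-stable subgroup $\Gamma'\subset A(K)$ with
$$A(K)\otimes\mathbb Q=\Gamma_{\mathbb Q}\oplus\Gamma'_{\mathbb Q}.$$
Let $y$ and $y'$ be tuples of generators of $\Gamma$ and $\Gamma'$. An $\operatorname{End}(A)$-linear combination of the entries of $(y,y')$ is torsion exactly when both of its parts are torsion. Hence $B_{(y,y')}=B_y\times B_{y'}$.

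By the Ribet–Bertrand theorem, $\operatorname{Gal}(M_yM_{y'}/K_\infty)$ has finite index in $\operatorname{Gal}(M_y/K_\infty)\times\operatorname{Gal}(M_{y'}/K_\infty)$. In other words,
$$m=[M_y\cap M_{y'}:K_\infty]<\infty.$$

Let $P\in A(L)$ be small. Write $P=P_1+P_2$ in $A(\bar K)$, with $\bar P_1\in\Gamma_{\mathbb Q}$ and $\bar P_2\in\Gamma'_{\mathbb Q}$. Both $P$ and $P_1$ are defined over $M_y$, while $P_2$ is defined over $M_{y'}$. So $P_2\in A(M_y\cap M_{y'})$. Its trace to $K_\infty$ has class $m\bar P_2$. Thus
$$m\bar P_2\in\Gamma'_{\mathbb Q}\cap\bigl(A(K_\infty)/A_{\rm tor}\bigr).$$

By Larsen's theorem [La], this intersection is free of finite rank. It is therefore a fixed lattice in $\Gamma'\otimes\mathbb R$. The projection $A(K)\otimes\mathbb R\to\Gamma'\otimes\mathbb R$ is continuous for the Néron–Tate norm. So $\bar P_2=0$ once $\|P\|$ is small enough, and then $P$ has a nonzero multiple in $\Gamma$. ∎

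## References

[Am] F. Amoroso, *On a conjecture of G. Rémond*, Ann. Sc. Norm. Super. Pisa 15 (2016).

[AD] F. Amoroso, R. Dvornicich, *A lower bound for the height in abelian extensions*, J. Number Theory 80 (2000).

[ADZ] F. Amoroso, S. David, U. Zannier, *On fields with Property (B)*, Proc. Amer. Math. Soc. 142 (2014).

[AT] F. Amoroso, L. Terracini, *Bogomolov property and Galois representations*, preprint (2024).

[AZ] F. Amoroso, U. Zannier, *A relative Dobrowolski lower bound over abelian extensions*, Ann. Sc. Norm. Super. Pisa 29 (2000).

[BS] M. Baker, J. Silverman, *A lower bound for the canonical height on abelian varieties over abelian extensions*, Math. Res. Lett. 11 (2004).

[Be] D. Bertrand, *Galois representations and transcendental numbers*, in New Advances in Transcendence Theory, Cambridge, 1988.

[Bl] D. Blasius, *A p-adic property of Hodge classes on abelian varieties*, in Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

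[Bo] F. Bogomolov, *Sur l'algébricité des représentations ℓ-adiques*, C. R. Acad. Sci. Paris 290 (1980).

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[Co] J. Commelin, *The Mumford–Tate conjecture for products of abelian varieties*, Algebr. Geom. 6 (2019).

[CDPT] A. Conti, I. Del Corso, A. Plessis, L. Terracini, *Small points in radical extensions of number fields*, arXiv:2607.29208.

[CT] A. Conti, L. Terracini, *Bogomolov property for Galois representations with big local image*, arXiv:2503.14052.

[De] P. Deligne, *Hodge cycles on abelian varieties*, in Lecture Notes in Math. 900, 1982.

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic Pro-p Groups*, 2nd ed., Cambridge, 1999.

[FA] G. Fernández-Alcober, *Omega subgroups of powerful p-groups*, Israel J. Math. 162 (2007).

[Fo] J.-M. Fontaine, *Sur certains types de représentations p-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti–Tate*, Ann. of Math. 115 (1982).

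[FM] J.-M. Fontaine, B. Mazur, *Geometric Galois representations*, in Elliptic Curves, Modular Forms, and Fermat's Last Theorem, International Press, 1995.

[GHP] R. Grizzard, P. Habegger, L. Pottmeyer, *Small points and free abelian groups*, Int. Math. Res. Not. (2015).

[Ha] P. Habegger, *Small height and infinite nonabelian extensions*, Duke Math. J. 162 (2013).

[La] M. Larsen, *A Mordell–Weil theorem for abelian varieties over fields generated by torsion points*, arXiv preprint (2005).

[Pi] R. Pink, *ℓ-adic algebraic monodromy groups, cocharacters, and the Mumford–Tate conjecture*, J. Reine Angew. Math. 495 (1998).

[Pir] P. Piras, *Bogomolov property for modular Galois representations with nontrivial nebentypus*, arXiv:2603.13523.

[Ré] G. Rémond, *Généralisations du problème de Lehmer et applications à la conjecture de Zilber–Pink*, Panor. Synthèses 52 (2017).

[Ri] K. Ribet, *Kummer theory on extensions of abelian varieties by tori*, Duke Math. J. 46 (1979).

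[Sa] S. Sahu, *Supersingular primes and Bogomolov property*, preprint (2025).

[Se1] S. Sen, *Ramification in p-adic Lie extensions*, Invent. Math. 17 (1972).

[Se2] S. Sen, *Lie algebras of Galois groups arising from Hodge–Tate modules*, Ann. of Math. 97 (1973).

[S] J.-P. Serre, *Un critère d'indépendance pour une famille de représentations ℓ-adiques*, Comment. Math. Helv. 88 (2013).

[Te] L. Terracini, *The Bogomolov Property through Galois Representations*, arXiv:2606.27203.

[Za] Yu. Zarhin, *Hyperelliptic Jacobians without complex multiplication*, Math. Res. Lett. 7 (2000).
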